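\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\renewcommand{\L}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\renewcommand{\P}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sE}{\mathscr E}
\newcommand{\sG}{\mathscr G}
\newcommand{\sS}{\mathscr S}
\newcommand{\sU}{\mathscr U}
\newcommand{\sV}{\mathscr V}
\newcommand{\sW}{\mathscr W}
\newcommand{\sX}{\mathscr X}
\newcommand{\oo}{\mathbin{\bar\otimes}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
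\newcommand{\SL}{\operatorname{SL}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{The isomorphism problem for von Neumann algebras\\ of graph products and of finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We determine the complexity of the classification problem for group von Neumann algebras. Answering a question of Sasyk and T\"ornquist, we prove that W$^*$-equivalence is a complete orbit equivalence relation, and that this is already so for finitely generated groups. The proof rests on an exact classification of the II$_1$ factors of a family of graph products of property (T) and locally finite groups. The complete invariant is a weighted graph, whose weights are determined only up to a summable error.
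\end{abstract}

\section{Introduction}

Two countable groups $\Ga$ and $\La$ are \emph{W$^*$-equivalent} if their von Neumann algebras $\L(\Ga)$ and $\L(\La)$ are isomorphic. Understanding this relation has been a central aim of the subject since Murray and von Neumann \cite{MvN43}. It can be very coarse: all icc amenable groups are W$^*$-equivalent \cite{Co76}. It can also be as fine as possible: Popa's deformation/rigidity theory has produced groups which are determined by their von Neumann algebras \cite{IPV10,CIOS21}. Recent work has revealed unexpected isomorphisms between free group factors \cite{OAI26} and between property (T) group factors \cite{Zh26}.

Graph products, introduced by Green \cite{Gr90}, have become a testing ground for this classification problem. Chifan, Davis and Drimbe \cite{CDD22,CDD23} described all isomorphisms between the factors of graph products of certain property (T) groups over cycles of cliques. Classification theorems for much larger classes of graphs and vertex algebras were then proved by Borst, Caspers and Chen \cite{BCC24}, Drimbe and Vaes \cite{DV25}, and Horbez and Ioana \cite{HI25}. In these theorems the factor determines the graph, together with data attached to each vertex separately.

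One would like to know what kind of invariant could classify group factors in general. Borel reducibility makes this question precise. Sasyk and T\"ornquist \cite{ST09a} showed that arbitrary separable II$_1$ factors cannot be classified by countable structures, and in \cite{ST09b} they asked how complex W$^*$-equivalence is. Rigidity theorems which recover a group or a graph from its factor give lower bounds, but these bounds cannot exceed the isomorphism relation of countable structures. To go further one must produce many isomorphisms that do not come from the groups, and at the same time prove that there are no others. This is what we do here.

\subsection{Statements of the main results}

Let $E$ and $F$ be equivalence relations on standard Borel spaces. Then $E$ is \emph{Borel reducible} to $F$ if there is a Borel map $f$ such that $x\,E\,y\Leftrightarrow f(x)\,F\,f(y)$. An \emph{orbit equivalence relation} is one induced by a Borel action of a Polish group. We say that $F$ is a \emph{complete orbit equivalence relation} if it is Borel reducible to some orbit equivalence relation and every orbit equivalence relation is Borel reducible to it. The $m$-generated groups are parametrized by the compact space of marked groups, that is, of normal subgroups of $\mathbb F_m$.

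\begin{main}\label{A}
There is $m\in\mathbb N$ such that W$^*$-equivalence of $m$-generated groups is a complete orbit equivalence relation. More precisely, for every Borel action of a Polish group $G$ on a standard Borel space $X$, there is a Borel assignment $x\mapsto\La_x$ of $m$-generated icc groups such that
\[
y\in G\cdot x\iff \L(\La_x)\cong\L(\La_y)\iff \L(\La_x)^t\cong\L(\La_y)\ \text{ for some }t>0 .
\]
W$^*$-equivalence of countable groups is a complete orbit equivalence relation as well.
\end{main}

Isomorphism of $m$-generated marked groups is a Borel relation with countable classes. Thus passing from a finitely generated group to its von Neumann algebra raises the complexity of the classification problem from this low level to the highest one allowed by the known upper bound \cite{ST09a}.

Theorem \ref{A} is deduced from a classification theorem for graph products. A \emph{weighted graph} $(\sG,w)$ is a simple graph $\sG=(\sV,\sE)$ on a countably infinite vertex set, with a function $w:\sV\to\{2^{-n}:n\geq3\}$. Two weighted graphs $(\sG,w)$ and $(\sG',w')$ are \emph{summably isomorphic} if there is a graph isomorphism $\sigma:\sG\to\sG'$ with
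\[
\sum_{v\in\sV}|w(v)-w'(\sigma(v))|<\infty .
\]
In Section \ref{sec.groups} we attach to $(\sG,w)$ an explicit graph product $\Ga(\sG,w)$ of locally finite groups and copies of $\SL_3(\Z)$, and a finitely generated group $\La(\sG,w)$ containing it. Both are icc.

\begin{main}\label{B}
For weighted graphs $(\sG,w)$ and $(\sG',w')$, the following are equivalent.
\begin{enumerate}
\item $(\sG,w)$ and $(\sG',w')$ are summably isomorphic.
\item $\L(\Ga(\sG,w))$ and $\L(\Ga(\sG',w'))$ are isomorphic.
\item $\L(\Ga(\sG,w))$ and $\L(\Ga(\sG',w'))$ are stably isomorphic.
\item $\L(\La(\sG,w))$ and $\L(\La(\sG',w'))$ are isomorphic.
\item $\L(\La(\sG,w))$ and $\L(\La(\sG',w'))$ are stably isomorphic.
\end{enumerate}
\end{main}

For instance, if $\sG$ is a half-line, then the factors attached to $w$ and $w'$ are isomorphic exactly when $w-w'\in\ell^1(\sV)$. The factor forgets the weight of each individual vertex, but remembers the asymptotic behavior of all of them. The other ingredient of Theorem \ref{A} is that this invariant is as complicated as possible.

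\begin{main}\label{C}
Every orbit equivalence relation is Borel reducible to summable isomorphism of weighted graphs.
\end{main}

Combining Theorem \ref{A} with known results of descriptive set theory, we obtain the following.

\begin{mcor}\label{D}
For $m$ as in Theorem \ref{A}, W$^*$-equivalence of $m$-generated groups has the following properties.
\begin{enumerate}
\item It is not Borel, and it admits no Borel assignment of countable structures as complete invariants.
\item It is Borel bireducible with isomorphism of separable C$^*$-algebras, and with homeomorphism of compact metrizable spaces.
\item Each of its classes is Borel, but the Borel ranks of the classes are unbounded in $\omega_1$.
\end{enumerate}
\end{mcor}

In contrast, an icc property (T) group is W$^*$-equivalent to only countably many groups \cite{Po06}. Our methods do not apply to finitely presented groups.

We close with some comments on the proofs and their sources. The weight $w(v)$ is the trace of a central projection in the algebra of a vertex group. Weights are changed by compressing with an infinite product of projections. This uses a compression formula for free products in the tradition of R\u adulescu and Dykema \cite{Ra92,DR00}. Conversely, property (T) vertex groups mark the subalgebras that an isomorphism must respect. This use of rigid subalgebras goes back to Ioana, Peterson and Popa \cite{IPP05}, and we apply it through the graph product version in \cite{CDD22}. The weights are then recovered from a measure class by Kakutani's theorem \cite{Ka48}.

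Finite generation comes from the embedding of B.~H.~Neumann and H.~Neumann \cite{NN59}. The new point is that the factor of the resulting two-generator group depends only on the \emph{factor} of the embedded group (Theorem \ref{thm.envelope}). The proof uses slowly varying unitaries, as in Berg's technique \cite{Be75}. Theorem \ref{C} is proved by letting a free group act on a suitable median graph. For related work on which Polish groups induce complete orbit equivalence relations, see \cite{DLP26}.

\section{Preliminaries}

\subsection{Terminology}
All von Neumann algebras are tracial, with trace $\tau$, and have separable predual. We write $\sU(\M)$ for the unitary group of $\M$, $\cZ(\M)$ for its center, $u_g$ for the canonical unitaries of a group algebra, and $\R$ for the hyperfinite II$_1$ factor. If $\P\subset p\M p$ has unit $p$, then $\P^c$ denotes its relative commutant in $p\M p$. Primes never denote commutants. The left (right) support of a subset of $\M$ is the supremum of the left (right) supports of its elements. Two II$_1$ factors are \emph{stably isomorphic} if one is isomorphic to an amplification of the other.

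\subsection{Graph product groups}
Given a countable simple graph with vertex set $\mathscr Y$ and groups $(\Ga_a)_{a\in\mathscr Y}$, the graph product $\Ga$ is obtained from their free product by making the groups of adjacent vertices commute. We write $\lk(a)$ for the set of neighbors of $a$ and $\st(a)=\lk(a)\cup\{a\}$. For $\sS\subset\mathscr Y$, the subgroup $\Ga_\sS$ generated by $(\Ga_a)_{a\in\sS}$ is a retract of $\Ga$, and an intersection of such subgroups is the subgroup of the intersection. For every vertex $b$,
\begin{equation}\label{eq.split}
\Ga=\Ga_{\mathscr Y\setminus\{b\}}*_{\Ga_{\lk(b)}}\Ga_{\st(b)} .
\end{equation}

\begin{lem}\label{lem.gp}
If $1\neq x\in\Ga_a$, $g\in\Ga$ and $g^{-1}xg\in\Ga_\sS$, then $a\in\sS$ and $g\in\Ga_{\sS\cup\st(a)}$.
\end{lem}

\begin{proof}
The retraction onto $\Ga_a$ shows that $a\in\sS$. Let $b\notin\sS\cup\st(a)$. The same retraction shows that $x$ is not conjugate into $\Ga_{\lk(b)}$, so $x$ fixes at most one vertex of the Bass--Serre tree of \eqref{eq.split}. It fixes $\Ga_{\mathscr Y\setminus\{b\}}$ and $g\Ga_{\mathscr Y\setminus\{b\}}$, whence $g\in\Ga_{\mathscr Y\setminus\{b\}}$. Now intersect over $b$.
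\end{proof}

\subsection{Spaces of intertwiners}
Let $\P\subset p\M p$ and $\Q\subset q\M q$ be von Neumann subalgebras. An \emph{intertwiner} is a row $\xi\in M_{1,n}(p\M q)$ such that $a\xi=\xi\psi(a)$ for all $a\in\P$, where $\psi:\P\to M_n(\Q)$ is a normal, possibly non-unital, $*$-homomorphism. By Popa's theory \cite[Section 2]{Po03} (see also \cite[Section 2.1]{DV25}), the closed linear span in $L^2(\M)$ of the entries of all intertwiners equals the closed span of the $\P$-$\Q$-subbimodules of $pL^2(\M)q$ of finite right $\Q$-dimension. We denote by $\I(\P,\Q)$ the intersection of this space with $\M$.

The space $\I(\P,\Q)$ is $\sigma$-weakly closed. It is stable under left multiplication by $\P$ and $\P^c$, and under right multiplication by $\Q$ and $\Q^c$. One writes $\P\prec_\M\Q$ if $\I(\P,\Q)\neq0$. For a projection $r\in\P^c$, we have $\P r\prec_\M\Q$ if and only if $r\I(\P,\Q)\neq0$. Popa's criterion says that $\P\not\prec_\M\Q$ if and only if there are $u_n\in\sU(\P)$ with $\|E_\Q(xu_ny)\|_2\to0$ for all $x,y\in\M$.

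\begin{lem}\label{lem.int}
\begin{enumerate}
\item $\I(\P_1,\P_2)\,\I(\P_2,\P_3)\subset\I(\P_1,\P_3)$.
\item $\I(\P,\Q)^*\subset\I(\Q^c,\P^c)$.
\item If $H_1,H_2<G$ are countable groups, then the Fourier support of any element of $\I(\L(H_1),\L(H_2))\subset\L(G)$ lies in $\{g:[H_1:H_1\cap gH_2g^{-1}]<\infty\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\xi$ and $\eta$ are intertwiners, then so is the row $(\xi_i\eta_j)_{i,j}$. Approximate in $\|\cdot\|_2$, one variable at a time.

(2) Fix $\psi$ and let $\V\subset M_{1,n}(\M)$ be the space of its intertwiners. It is a $\P^c$-$\Q^c$-bimodule, it is stable under polar decomposition, and $\V\V^*\subset\P^c$. Choose a maximal family of partial isometries $\xi_k\in\V$ with orthogonal initial projections. By maximality $\xi=\sum_k(\xi\xi_k^*)\xi_k$ for every $\xi\in\V$, and $\sum_k\tau(\xi_k\xi_k^*)\leq n$. So the $L^2$-closure of $\V$ has finite left $\P^c$-dimension. The same holds for the closure of its image under each coordinate map. Take adjoints.

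(3) Let $f$ be the projection onto a bimodule of finite right dimension. This dimension equals $\sum_{gH_2\in G/H_2}\|f(u_g)\|_2^2$. The summand is invariant under left translation by $H_1$, so it vanishes on infinite orbits.
\end{proof}

We use the following form of transitivity \cite[Remark 3.8]{Va08}. Suppose that $\P$ is a II$_1$ factor and $\P\prec_\M\M_1$. Then a corner of $\M_1$ contains a copy $\P_1$ of a corner of $\P$ such that, for every $\M_2\subset\M_1$, the relation $\P_1\prec_{\M_1}\M_2$ implies $\P\prec_\M\M_2$.

\begin{thm}\label{thm.known}
Let $\P$ be a property (T) II$_1$ subfactor of a corner of $\M$.
\begin{enumerate}
\item \emph{\cite{CJ85,Po01}} If normal, unital, trace-preserving completely positive maps on $\M$ converge to the identity pointwise in $\|\cdot\|_2$, then they converge uniformly on $\sU(\P)$.
\item \emph{\cite[Theorem 5.1]{IPP05}} If $\M=\M_1*_{\M_0}\M_2$, then $\P\prec_\M\M_1$ or $\P\prec_\M\M_2$.
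\item \emph{\cite[Theorem 6.1]{CDD22}} If $\M=\L(\Ga)$ for a graph product $\Ga$ over a finite graph, then $\P\prec_\M\L(\Ga_{\mathscr C})$ for some complete subgraph $\mathscr C$.
\end{enumerate}
\end{thm}

\section{Groups associated with weighted graphs}\label{sec.groups}

\subsection{The graph product}
Let $\Alt(\mathbb N)$ be the group of finitely supported even permutations of $\mathbb N$. We use three kinds of building blocks.

\begin{itemize}
\item For $n\geq3$, let $A_n=(\Z/2\Z)^n$ and $S_n=\Alt(\mathbb N)\wr\SL_n(\Z/2\Z)$. Put $C_n=A_n\rtimes S_n$, where $S_n$ acts through $\SL_n(\Z/2\Z)$. The group $S_n$ is icc and locally finite, and has two orbits on the dual of $A_n$. Hence $\L(C_n)\cong\R\oplus\R$. Its minimal central projections are $e=2^{-n}\sum_{a\in A_n}u_a$, which has trace $2^{-n}$, and $1-e$.
\item Let $F$ be the free product of countably infinitely many copies of $\Alt(\mathbb N)$. Since $\R*\R\cong\L(\mathbb F_2)$ by \cite{Dy93}, we have $\L(F)\cong\L(\mathbb F_\infty)$.
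\item Let $K=\SL_3(\Z)$, an icc group with property (T).
\end{itemize}
All these groups are exact, perfect, and generated by involutions. For the last point in the case of $K$, note that $\left(\begin{smallmatrix}1&-1\\0&-1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and complete both factors by a diagonal entry $-1$.

Fix a weighted graph $(\sG,w)$. View edges as two-element subsets of $\sV$, and put
\[
\sX=\{\emptyset\}\cup\{\{v\}:v\in\sV\}\cup\sE .
\]
If $w(v)=2^{-n}$, let $C_v$ be a copy of $C_n$. Let $A_v\lhd C_v$ be the copy of $A_n$, and $e_v\in\L(A_v)$ the copy of $e$, so that $\tau(e_v)=w(v)$. Take copies $F_v$ ($v\in\sV$) of $F$ and $K_X$ ($X\in\sX$) of $K$. We define $\Ga=\Ga(\sG,w)$ as the graph product of all these groups with the following commutations:
\begin{itemize}
\item $C_v$ and $F_v$ commute with $C_u$ and $F_u$ whenever $u\neq v$;
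\item $K_X$ commutes with every $C_v$, and with $F_v$ for $v\in X$.
\end{itemize}
Expanding each $F_v$ exhibits $\Ga$ as a graph product of locally finite groups and copies of $\SL_3(\Z)$, but we keep $F_v$ as a single vertex group. Consider the subgroups
\[
\Sigma=\bigoplus_{v\in\sV}(C_v*F_v),\qquad
\Sigma_X=\bigoplus_{v\in X}(C_v*F_v)\oplus\bigoplus_{v\notin X}C_v\quad(X\in\sX).
\]
Then $\Ga$ is obtained from $\Sigma$ by amalgamating $\Sigma_X\times K_X$ over $\Sigma_X$, for every $X\in\sX$. We write
\[
\N=\L(\Sigma),\qquad\N_X=\L(\Sigma_X),\qquad\B=\N_\emptyset,\qquad\cZ_X=\cZ(\N_X).
\]
Since $C_v*F_v$ is icc, $\cZ_X$ is generated by the projections $e_v$ with $v\notin X$.

\subsection{The finitely generated group}\label{sec.fg}
Let $H$ be a countable icc group which is perfect and generated by involutions. Enumerate its involutions as $h_1,h_2,\dots$, and define $f\in H^\Z$ by $f(2^k)=h_k$ for $k\geq1$, and $f(j)=1$ for all other $j$. Following \cite{NN59}, put
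\[
\Delta(H)=\langle f,s\rangle<H^\Z\rtimes\Z ,
\]
where $s$ generates $\Z$ and $(sxs^{-1})(j)=x(j-1)$. We identify $H$ with its copy in coordinate $0$.

The function $f_k=s^{-2^k}fs^{2^k}$ has value $h_k$ at $0$, and support $\{2^j-2^k:j\geq1\}$. For $k\neq l$ these supports meet only at $0$, so $[f_k,f_l]=[h_k,h_l]\in H$. The commutators $[h_k,h_l]$ generate a normal subgroup of $H$ with abelian quotient, hence they generate $H$. Therefore $\Delta(H)$ contains the direct sum $H^{(\Z)}$ as a normal subgroup. The support of $f$ meets each of its nontrivial translates in at most one point, so $\Delta(H)/H^{(\Z)}$ is metabelian.

Fix once and for all a non-exact icc group $T$ with property (T). To obtain one, take a finitely generated non-exact group $A$ \cite{Os20}. By \cite{CIOS21} (see \cite[Theorem 3.3]{CDD22}), there is a property (T) regular wreath-like product with base $A$ and icc acting group. Such a group is icc and contains $A$. We now define
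\[
\La=\La(\sG,w)=\Delta(\Ga)*_\Ga(\Ga\times T).
\]
If $T$ has $m-2$ generators, then $\La$ has $m$ generators. Theorem \ref{B} will hold for any choice of the enumerations of involutions.

Exactness is preserved by amalgamated free products, extensions and increasing unions (see \cite{BO08}). Hence $\Ga$ and $\Delta(\Ga)$ are exact.

\subsection{Commensurators}
To treat both groups at once, we use the following convention:
\begin{equation}\label{eq.conv}
\text{either }\ \widehat G=\Ga\text{ and }\widehat K_X=K_X,\qquad\text{or }\ \widehat G=\La\text{ and }\widehat K_X=K_X\times T .
\end{equation}

\begin{lem}\label{lem.comm}
Let $g\in\widehat G$ and $X,Y\in\sX$.
\begin{enumerate}
\item If $\widehat K_X\cap g\widehat K_Yg^{-1}$ has finite index in $\widehat K_X$, then $X=Y$ and $g\in\widehat K_X\times\Sigma_X$.
\item If $\Sigma_\emptyset\cap g\Sigma_Yg^{-1}$ has finite index in $\Sigma_\emptyset$, then $g$ normalizes $A_v$ for every $v\notin Y$.
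\end{enumerate}
In particular, $\widehat G$ is icc.
\end{lem}

\begin{proof}
Assume first that $\widehat G=\Ga$. For (1), apply Lemma \ref{lem.gp} to a nontrivial element of $K_X\cap gK_Yg^{-1}$. For (2), apply it to a nontrivial element of $C_v\cap g\Sigma_Yg^{-1}$. It shows that $g$ lies in the subgroup generated by all vertex groups other than $F_v$. This subgroup has $C_v$ as a direct factor, so it normalizes $A_v$.

Now let $\widehat G=\La$, and consider the Bass--Serre tree of the amalgam defining $\La$. A nontrivial element of $T$ is not conjugate into $\Ga$, as the retraction onto $T$ shows. So it fixes only the vertex $\Ga\times T$. Under the hypothesis of (1), some such element also fixes $g(\Ga\times T)$. Thus $g\in\Ga\times T$, and the first case applies.

For (2), it suffices by the first case to prove that if $1\neq x\in\Ga$ and $g^{-1}xg\in\Ga$, then $g$ belongs to the subgroup $\Ga\cdot C_\La(\Ga)$. This is clear for $g\in\Ga\times T$. If $g\in\Delta(\Ga)$, then necessarily $g\in\Ga^\Z$, and $g(0)^{-1}g$ centralizes $\Ga$. In general, $x$ fixes the edges $\Ga$ and $g\Ga$, and hence all edges of the path $\Ga,\,g_1\Ga,\,\dots,\,g_1\cdots g_r\Ga$ joining them. Here $g=g_1\cdots g_r$, with each $g_i$ in $\Delta(\Ga)$ or in $\Ga\times T$. So each $g_i$ conjugates a nontrivial element of $\Ga$ into $\Ga$, and therefore lies in $\Ga\cdot C_\La(\Ga)$.

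Finally, by (1), an element with finite conjugacy class lies in $\widehat K_\emptyset\times\Sigma_\emptyset$. It is trivial because $\widehat K_\emptyset$ and $\Sigma$ are icc.
\end{proof}

\section{Summable isomorphism of weighted graphs}

This section is independent of the rest of the paper and contains the proof of Theorem \ref{C}.

A \emph{weighted structure} is a countable structure $J$ in a countable relational language, with a function $w:J\to\{2^{-n}:n\geq3\}$. Summable isomorphisms are defined as for graphs, and $\Aut_1(J)$ denotes the group of summable automorphisms. The map $\sigma\mapsto(w-w\circ\sigma^{-1},\sigma)$ identifies $\Aut_1(J)$ with a closed subgroup of $\ell^1(J)\rtimes\Sym(J)$. In this way $\Aut_1(J)$ is a Polish group.

We need some standard facts on median graphs, that is, $1$-skeleta of CAT(0) cube complexes \cite{Ch00,Ro98}.
\begin{itemize}
\item Opposite edges of a $4$-cycle are called parallel, and parallelism is extended transitively. Each parallelism class is dual to a \emph{wall}, a partition of the vertices into two convex \emph{half-spaces}. A geodesic crosses exactly the walls separating its endpoints, once each.
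\item Two walls \emph{cross} if all four intersections of their half-spaces are nonempty. Two edges with a common vertex and crossing walls span a $4$-cycle.
\item Finite sets have finite convex hulls. If $C$ is convex and nonempty, every vertex $x$ has a \emph{gate} in $C$: a vertex of $C$ which, for each $y\in C$, lies on a geodesic from $x$ to $y$.
\item The product of a median graph with an edge is median. Gluing two median graphs along isomorphic convex subgraphs gives a median graph in which both are convex.
\end{itemize}

\begin{prop}\label{prop.polish}
Let $H$ be a Polish group, $I$ a countable set, and $\rho:H\to\Sym(I)$ a continuous homomorphism. There are a weighted structure $J$, having $I$ as one of its unary relations, and a continuous surjective homomorphism $\pi:\Aut_1(J)\to H$, such that $\sigma|_I=\rho(\pi(\sigma))$ for all $\sigma\in\Aut_1(J)$.
\end{prop}

\begin{proof}
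Write $I=\{i_1,i_2,\dots\}$; this set may be finite or empty. Let $d\leq1/2$ be a compatible left-invariant metric on $H$. Let $D$ be the free group on generators $s_{n,k}$ ($n\geq1$, $k\in\mathbb N$). Let $D_n$ be the subgroup generated by those with first index at most $n$, and $D_0=\{1\}$. Choose increasing finite sets $E_n\subset D_{n-1}$ with $E_1=\{1\}$ and union $D$.

\medskip\noindent\emph{Step 1: a median graph.}
We construct inductively a homomorphism $\pi:D_n\to H$ and a left-invariant median graph $Y_n$ with vertex set $D_n$. Let $Y_0$ be a point. Given $Y_{n-1}$, let $Z_n$ be the convex hull of $E_n$ in $Y_{n-1}$. Let $U_n$ be the set of $h\in H$ such that, for all $z\in Z_n$, the element $\pi(z)^{-1}h\pi(z)$ is within $2^{-n}$ of $1$ and fixes $i_j$ for all $j<n$. Since $Z_n$ is finite, $U_n$ is a neighborhood of $1$. Also $U_1=H$. Choose the elements $\pi(s_{n,k})$, $k\in\mathbb N$, to form a dense subset of $U_n$.

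The edges of $Y_n$ are the $D_n$-translates of the edges of $Y_{n-1}$, which keep their levels, and the new edges
\[
\{gz,\,gs_{n,k}z\}\qquad(g\in D_n,\ k\in\mathbb N,\ z\in Z_n),
\]
which have \emph{level} $n$. The group $D_n$ is the free product of $D_{n-1}$ and the free group on the $s_{n,k}$. So $Y_n$ is a tree of copies of $Y_{n-1}$, in which adjacent copies are joined by a band $Z_n\times\text{(edge)}$. Hence $Y_n$ is median and $Y_{n-1}$ is convex in it. The union $Y$ of the $Y_n$ is a left-invariant median graph on $D$.

A $4$-cycle of $Y_n$ lies in a copy of $Y_{n-1}$ or in a band. By induction, every $4$-cycle of $Y$ therefore has the form $gz,\,gz',\,gs_{n,k}z',\,gs_{n,k}z$, where $\{z,z'\}$ is an edge of $Z_n$. So parallel edges have the same level, and we may speak of the level of a wall. Moreover:
\begin{equation}\label{eq.square}
\text{in a $4$-cycle, the two oriented edges of lower level are $D$-translates of each other.}
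\end{equation}

Give a wall of level $n$ the mass $2^{-n}$. An \emph{orientation} is a choice of one half-space for every wall, and we identify a vertex with the orientation pointing towards it. Let $\delta(x,y)$ be the total mass of the walls on which the orientations $x$ and $y$ differ. If $x,y\in D$ are joined by an edge of level $n$, then $x^{-1}y=z^{-1}s_{n,k}^{\pm1}z$ with $z\in Z_n$. So $d(\pi(x),\pi(y))\leq2^{-n}$, and $\rho\pi(x)$ and $\rho\pi(y)$ agree on $i_j$ for $j<n$. Following a geodesic, we get
\begin{equation}\label{eq.lip}
d(\pi(x),\pi(y))\leq\delta(x,y)\qquad(x,y\in D).
\end{equation}

\noindent\emph{Step 2: convex subgroups.}
Let $P_n<D$ be the subgroup of vertices joined to $1$ by edges of level $>n$. Two vertices are in the same left coset of $P_n$ exactly when no wall of level $\leq n$ separates them. Let $Z\ni1$ be a finite connected subgraph whose edges have level $\leq n$. Let $P(Z,n)$ be the group of $g\in P_n$ which fix both half-spaces of every wall dual to an edge of $Z$. We claim that $P(Z,n)$ is convex.

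It suffices to show that if $g\in P(Z,n)$, and $x$ is a neighbor of $1$ on a geodesic from $1$ to $g$, then $x\in P(Z,n)$. The wall $\mathfrak w$ between $1$ and $x$ has level $>n$. Hence $x\in P_n$, and $\mathfrak w$ separates $Z$ from $gZ$. A wall dual to an edge of $Z$ is also dual to an edge of $gZ$, so it crosses $\mathfrak w$.

Suppose that $z\in Z$ and that $\{z,xz\}$ is an edge dual to $\mathfrak w$, as is the case for $z=1$. If $\{z,z'\}$ is an edge of $Z$, then these two edges span a $4$-cycle. By \eqref{eq.square}, its fourth vertex is $xz'$. So $\{z',xz'\}$ is dual to $\mathfrak w$ too. Since $Z$ is connected, $x$ maps every oriented edge of $Z$ to a parallel one. This proves the claim.

\medskip\noindent\emph{Step 3: the structure.}
Let $J$ be the disjoint union of $I$, the set of half-spaces of $Y$, and the sets $D/P_n$ ($n\geq1$). The group $D$ acts on $J$, through $\rho\pi$ on $I$. As relations we take $I$ and all $D$-orbits on finite powers of $J$. Thus $\Aut(J)$ is the closure of $D$ in $\Sym(J)$. A half-space of level $n$ gets weight $2^{-n-2}$ if it contains $1$, and $2^{-n-3}$ otherwise. All other points get weight $1/8$.

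The group $\Aut(J)$ acts on orientations. If $o$ is the orientation of the vertex $1$, then
\[
\|w\circ\sigma^{-1}-w\circ\sigma'^{-1}\|_1=\tfrac14\,\delta(\sigma o,\sigma'o)\qquad(\sigma,\sigma'\in\Aut(J)).
\]
In particular $D<\Aut_1(J)$. We claim that $D$ is dense.

Fix $\sigma\in\Aut_1(J)$, a finite set $E\subset J$, and $\varepsilon>0$. Choose $g_k\in D$ converging to $\sigma$ pointwise on $J$. Take a finite connected subgraph $Z\ni1$ which meets every coset in $E$ and has an edge dual to the wall of every half-space in $E$. Let $n$ exceed the levels of the edges of $Z$, and all $l$ and $j$ such that $E$ meets $D/P_l$ or contains $i_j$.

Then $P(Z,n)$ fixes $E$ pointwise. This is clear for half-spaces, and was noted in Step 1 for the points $i_j$. For cosets, let $g\in P(Z,n)$ and $z\in Z$. The same walls separate $1$ from $z$ and $g$ from $gz$. Hence the walls separating $z$ from $gz$ are those separating $1$ from $g$, and so $gzP_l=zP_l$ for $l\leq n$.

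After discarding finitely many terms, all $g_k$ lie in one left coset $C$ of $P(Z,n)$, and all elements of $C$ agree with $\sigma$ on $E$. Since $\delta(g_1,\sigma o)<\infty$, there is a finite set $S$ of walls on which $g_1$ and $\sigma o$ differ, with total mass larger than $\delta(g_1,\sigma o)-\varepsilon$. Intersect $C$ with the half-spaces that $\sigma o$ chooses for the walls in $S$. By Step 2 the resulting set is convex, and it contains $g_k$ for large $k$. Let $g$ be the gate of $g_1$ in it. Every wall separating $g_1$ from $g$ separates $g_1$ from $g_k$ for all large $k$, so $g_1$ and $\sigma o$ differ on it. These walls include $S$. Hence $\delta(g,\sigma o)<\varepsilon$, and the claim follows.

\medskip\noindent\emph{Step 4: the homomorphism.}
By \eqref{eq.lip}, $\pi$ is continuous on the dense subgroup $D$. As $H$ is Polish, $\pi$ extends to a continuous homomorphism on $\Aut_1(J)$. The formula $\sigma|_I=\rho(\pi(\sigma))$ holds by continuity.

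We have $\delta(s_{n,k},1)=2^{-n}$. Also, $s_{n,k}$ maps every edge of $Z_n$ to a parallel edge, fixes $zP_l$ for $z\in Z_n$ and $l<n$, and fixes $i_j$ for $j<n$. So $s_{n,k}\to1$ in $\Aut_1(J)$ as $n\to\infty$, uniformly in $k$. Consequently, the closure of the image of any neighborhood of $1$ contains some $U_n$. It follows that preimages of closed nowhere dense sets are nowhere dense. By Baire's theorem the image of $\pi$ is not meager. Being an analytic subgroup, it is open by Pettis' theorem. It is dense because $U_1=H$. Hence $\pi$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $X$ be a standard Borel space with a Borel action of a Polish group $G$. By \cite[Theorem 2.6.6]{BK96}, $X$ embeds equivariantly in a compact metrizable $G$-space, which we may take to be infinite. This space embeds in its space $Q$ of probability measures, and it suffices to treat the action on $Q$. By Keller's theorems \cite{Ke31}, $Q$ is homeomorphic to the Hilbert cube, and the Polish group $L=\operatorname{Homeo}(Q)$ acts transitively on it. Let $\kappa:G\to L$ be the action, and fix $q_0\in Q$.

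Proposition \ref{prop.polish}, applied to $L$ and the empty set, gives a Polish group $\widetilde L$, a continuous surjective homomorphism $\pi:\widetilde L\to L$, and a continuous injective homomorphism $\widetilde L\to\Sym(I)$ for some countable set $I$. Consider the Polish groups
\[
H_1=\{(g,l)\in G\times\widetilde L:\kappa(g)=\pi(l)\},\qquad H_2=\{l\in\widetilde L:\pi(l)q_0=q_0\},
\]
with their natural homomorphisms $\rho_1,\rho_2$ to $\widetilde L\subset\Sym(I)$. The quotient map $\widetilde L\to\widetilde L/H_2$ has a Borel section, so there is a Borel map $q\mapsto l_q\in\widetilde L$ with $\pi(l_q)q_0=q$. Since $\pi$ is onto,
\begin{equation}\label{eq.double}
q'\in G\cdot q\iff l_{q'}\in\rho_1(H_1)\,l_q\,\rho_2(H_2).
\end{equation}

Apply Proposition \ref{prop.polish} to $\rho_1$ and $\rho_2$ to get weighted structures $J_1$ and $J_2$, in disjoint languages. Let $J(q)$ be their disjoint union, with a unary relation for each part. Add the graph of $l_q$, viewed as a bijection from $I\subset J_2$ onto $I\subset J_1$. A summable isomorphism $J(q)\to J(q')$ is a pair $(\sigma_1,\sigma_2)\in\Aut_1(J_1)\times\Aut_1(J_2)$ such that $\sigma_1l_q=l_{q'}\sigma_2$ on $I$. By \eqref{eq.double}, such a pair exists if and only if $q'\in G\cdot q$.

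It remains to code a weighted structure $J$ by a weighted graph. Give the points of $J$ a common color. For each $k$-ary relation symbol $R$ and each tuple in $R$, add a vertex of color $R$, and $k$ vertices of colors $(R,1),\dots,(R,k)$. Join the $j$-th of these to the vertex of color $R$ and to the $j$-th entry of the tuple. The resulting graph has no triangles. Number the colors by integers $c\geq3$, and join each vertex of color $c$, by a single edge, to a new complete graph on $c$ vertices. Give all added vertices the weight $1/8$.

The colored vertices are those lying in no triangle, and their colors can be read off from the graph. So isomorphisms of the graphs restrict to isomorphisms of the structures, every isomorphism of the structures extends, and summability is preserved in both directions. The construction is Borel.
\end{proof}

\section{Constructing isomorphisms}

\subsection{Changing the weights}
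The following compression formula is a variant of those in \cite{Ra92,DR00}. We include a proof, because we need the isomorphism to fix the first free factor.

\begin{lem}\label{lem.compress}
Let $\P$ be a finite direct sum of II$_1$ factors, and let $p\in\P$ be a projection with central support $1$. For the normalized traces, there is a trace-preserving isomorphism
\[
p\,(\P*\L(\mathbb F_\infty))\,p\cong p\P p*\L(\mathbb F_\infty)
\]
which is the identity on $p\P p$.
\end{lem}

\begin{proof}
There is a matrix $(x_{ki})_{k,i\geq0}$ over $\P$, with finitely many nonzero entries in each row and column, such that
\[
\sum_kx_{ki}^*x_{ki'}=\delta_{ii'}\,p,\qquad\sum_ix_{ki}x_{k'i}^*=\delta_{kk'}\,1 .
\]
Indeed, we may work in one summand, where $p$ has trace $t>0$. Cut the $k$-th copy of $1$ and the $i$-th copy of $p$ into projections whose traces are the lengths of the intervals $[k,k+1)\cap[it,(i+1)t)$. Let $x_{ki}$ be a partial isometry between the corresponding pieces.

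Represent $\P*\L(\mathbb F_\infty)$ on the full Fock space over $\P$ \cite{Sh99}. It is generated by $\P$ and the circular elements $c_{kl}=\ell_{kl}+r_{kl}^*$. For creation operators $a,a'$ in the family $(\ell_{kl},r_{kl})_{k,l\geq0}$, we have
\[
a^*ba'=\delta_{aa'}\,\tau(b)1\quad(b\in\P),\qquad a^*|_{L^2(\P)}=0 .
\]
These rules determine the joint moments of $\P$ and the $c_{kl}$. Put
\[
\tilde\ell_{ij}=\tau(p)^{-1/2}\sum_{k,l}x_{ki}^*\ell_{kl}x_{lj},\qquad
\tilde r_{ij}=\tau(p)^{-1/2}\sum_{k,l}x_{lj}^*r_{kl}x_{ki}.
\]
For $b\in p\P p$ we have
\[
\tilde\ell_{ij}^{\,*}\,b\,\tilde\ell_{i'j'}=\tau(p)^{-1}\sum_{k,l}\tau(x_{ki}bx_{ki'}^*)\,x_{lj}^*x_{lj'}=\delta_{ii'}\delta_{jj'}\frac{\tau(b)}{\tau(p)}\,p .
\]
The same computation applies to the $\tilde r_{ij}$, and mixed products vanish. So the new operators obey the same rules relative to $p\P p$ and its normalized trace. Hence $p\P p$ and the elements
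\[
\tilde c_{ij}=\tilde\ell_{ij}+\tilde r_{ij}^{\,*}=\tau(p)^{-1/2}\sum_{k,l}x_{ki}^*c_{kl}x_{lj}
\]
generate a copy of $p\P p*\L(\mathbb F_\infty)$. Since $c_{kl}=\tau(p)^{1/2}\sum_{i,j}x_{ki}\tilde c_{ij}x_{lj}^*$, this copy is the whole corner.
\end{proof}

\begin{prop}\label{prop.corner}
Let $w$ and $w'$ be weights on the same graph $\sG$, and let $\M=\L(\Ga(\sG,w))$. Suppose that $p_v\in\L(C_v)$, $v\in\sV$, are projections with central support $1$ such that
\[
\sum_v\tau(1-p_v)<\infty,\qquad\tau(p_ve_v)=w'(v)\tau(p_v).
\]
Then $p=\prod_vp_v$ is nonzero, and $p\M p\cong\L(\Ga(\sG,w'))$.
\end{prop}

\begin{proof}
We use primes for the objects attached to $w'$. For every finite $S\subset\sV$, the central support of $p$ in $\B$ dominates $\prod_{v\notin S}p_v$. These projections increase to $1$, so $p$ has central support $1$ in $\B$.

The algebra $p_v\L(C_v)p_v$ is a sum of two copies of $\R$, with normalized traces $w'(v)$ and $1-w'(v)$. By Lemma \ref{lem.compress}, there is a trace-preserving isomorphism $p_v\L(C_v*F_v)p_v\to\L(C_v'*F_v')$ carrying $p_v\L(C_v)p_v$ onto $\L(C_v')$. The algebra $p\N p$ is the infinite tensor product of the corners $p_v\L(C_v*F_v)p_v$. So we obtain a trace-preserving isomorphism $\alpha:p\N p\to\N'$ with $\alpha(p\N_Xp)=\N'_X$ for all $X\in\sX$.

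Since $\N_X$ commutes with $\L(K_X)$, any word in $\N$ and the algebras $\L(K_X)$ can be rewritten as the sum of an element of $\N$ and of \emph{reduced words} $y_0x_1y_1\cdots x_ky_k$. Here $k\geq1$, $y_i\in\N$, $x_i\in\L(K_{X_i})$, $\tau(x_i)=0$, and $E_{\N_{X_i}}(y_i)=0$ whenever $X_i=X_{i+1}$. Reduced words have trace $0$, by the normal form theorem for amalgams. This rule computes the trace of every word from $\N$, its trace, and its subalgebras $\N_X$.

As $p\in\B\subset\N_X$, the same rule holds for $p\N p$, the subalgebras $p\N_Xp$, and the copies $\L(K_X)p$ of $\L(K)$. Therefore $\alpha$ extends to a trace-preserving isomorphism from the von Neumann algebra generated by $p\N p$ and the $\L(K_X)p$ onto $\L(\Ga')$.

Finally, choose partial isometries $b_k\in\B$ with $b_k^*b_k\leq p$ and $\sum_kb_kb_k^*=1$. For $x\in\L(K_X)$ we have $x=\sum_kb_k(xp)b_k^*$. So $\M$ is generated by $\N$ and the $\L(K_X)p$, and hence $p\M p$ is generated by $p\N p$ and the $\L(K_X)p$.
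\end{proof}

\begin{cor}\label{cor.flex}
If $(\sG,w)$ and $(\sG',w')$ are summably isomorphic, then $\L(\Ga(\sG,w))\cong\L(\Ga(\sG',w'))$.
\end{cor}

\begin{proof}
Apply Proposition \ref{prop.corner} with $w'=w$, taking one $p_v$ to have constant center-valued trace $t\in(0,1]$ and all others equal to $1$. This shows that each of our factors is isomorphic to all its amplifications. So it suffices to prove stable isomorphism.

We may assume that $\sG=\sG'$ and $\sum_v|w(v)-w'(v)|<\infty$. By comparing both weights with $\min(w,w')$, we may assume that $w'\leq w$. If $w'(v)=w(v)$, put $p_v=1$. Otherwise put $p_v=1-e_v+q_v$, where $q_v\leq e_v$ is a projection in $\L(C_v)$ with $\tau(q_v)=w'(v)\tau(p_v)$. In the second case $w'(v)\leq w(v)/2$, so
\[
\tau(1-p_v)\leq w(v)\leq2(w(v)-w'(v)).
\]
Thus Proposition \ref{prop.corner} applies.
\end{proof}

\subsection{Passing to finitely generated groups}

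\begin{thm}\label{thm.envelope}
Let $H$ and $H'$ be countable icc groups which are perfect and generated by involutions. For any enumerations of their involutions, every isomorphism $\alpha:\L(H)\to\L(H')$ extends to a trace-preserving isomorphism $\L(\Delta(H))\to\L(\Delta(H'))$.
\end{thm}

\begin{proof}
Put $\P=\L(H')$, $\Delta=\Delta(H)=\langle f,s\rangle$ and $\Delta'=\Delta(H')=\langle f',s\rangle$. Consider the group $\sW=\sU(\P)^\Z\rtimes\Z$. It contains $\Delta'$. Applying $\alpha$ in each coordinate gives an embedding $\Delta\to\sW$, which we also denote by $\alpha$. Let
\[
\sW_0=\Big\{x\in\sU(\P)^\Z:\sum_j|1-\tau(x_j)|<\infty\Big\}.
\]
For unitaries $a$ and $b$ we have $|1-\tau(ab)|\leq2|1-\tau(a)|+2|1-\tau(b)|$. So $\sW_0$ is a subgroup of $\sW$, and it is clearly normal.

For $x\in\sW_0$, the infinite tensor product $\Pi(x)=\bigotimes_jx_j$ converges in $\|\cdot\|_2$ to a unitary of $\L(H'^{(\Z)})$. The map $\Pi$ is a homomorphism, and $u_g\Pi(x)u_g^*=\Pi(gxg^{-1})$ for $g\in\Delta'$. Nontrivial group elements have trace $0$, so $\sW_0\cap\Delta'=H'^{(\Z)}$, and on this subgroup $\Pi(g)=u_g$. Therefore the formula $\Pi(xg)=\Pi(x)u_g$ extends $\Pi$ to a homomorphism
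\[
\Pi:\sW_0\Delta'\to\sU(\L(\Delta')).
\]

We next construct $y\in\sU(\P)^\Z$ such that
\begin{equation}\label{eq.slow}
y_0=1,\qquad y_{2^k}\,\alpha(u_{h_k})\,y_{2^k}^*=u_{h_k'}\ \ (k\geq1),\qquad\sum_j|1-\tau(y_jy_{j-1}^*)|<\infty .
\end{equation}
Put $y_j=1$ for $j\leq1$, and suppose that $y_j$ is defined for $j\leq2^k$, where $k\geq0$. Any two self-adjoint unitaries of trace $0$ in a II$_1$ factor are unitarily conjugate. So there is a unitary $z$ conjugating $\alpha(u_{h_{k+1}})$ to $u_{h'_{k+1}}$. After multiplying $z$ by a scalar, we can write $z=e^{ia}y_{2^k}$ with $a=a^*$, $\tau(a)=0$ and $\|a\|\leq2\pi$. Set
\[
y_{2^k+j}=e^{ija/2^k}y_{2^k}\qquad(1\leq j\leq2^k).
\]
Each of these $2^k$ steps contributes at most $2\pi^24^{-k}$ to the sum in \eqref{eq.slow}. Hence this sum is finite.

Define $\beta:\Delta\to\sW$ by $\beta(g)=y\alpha(g)y^{-1}$. By \eqref{eq.slow},
\[
\beta(f)=f',\qquad\beta(s)=(y_jy_{j-1}^*)_j\cdot s\in\sW_0\,s .
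\]
So $\beta(\Delta)\subset\sW_0\Delta'$, and $\Theta=\Pi\circ\beta$ is a homomorphism from $\Delta$ to $\sU(\L(\Delta'))$.

We check that $\tau(\Theta(g))=0$ for $g\neq1$. This is clear if $g\in H^{(\Z)}$. Otherwise $\alpha(g)\notin\sW_0$, and so $\beta(g)\notin\sW_0$ by normality. Then $\beta(g)=xg'$ with $x\in\sW_0$ and $g'\in\Delta'\setminus H'^{(\Z)}$, which gives $\tau(\Pi(x)u_{g'})=0$.

Thus $\Theta$ extends to a trace-preserving embedding $\L(\Delta)\to\L(\Delta')$. On the $j$-th copy of $\L(H)$ it equals $\operatorname{ad}(y_j)\circ\alpha$. So it extends $\alpha$, and its image contains $\L(H'^{(\Z)})$. The image then contains $u_s$ as well as $u_{f'}$, so $\Theta$ is onto.
\end{proof}

\section{Rigid subalgebras}

We use the convention \eqref{eq.conv}, and put
\[
\M=\L(\widehat G),\qquad\Q_X=\L(\widehat K_X),\qquad\P_X=\Q_X\oo\N_X .
\]
The $\Q_X$ are mutually isomorphic property (T) factors. By Lemmas \ref{lem.int}(3) and \ref{lem.comm}(1),
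\begin{equation}\label{eq.mal}
\I(\Q_X,\Q_X)=\P_X,\qquad\I(\Q_X,\Q_Y)=0\quad(X\neq Y).
\end{equation}
In particular, $\Q_X^c=\N_X$ and $\P_X^c=\cZ(\P_X)=\cZ_X$.

\begin{prop}\label{prop.locate}
If a subfactor $\P$ of a corner of $\M$ is stably isomorphic to $\Q_\emptyset$, then $\P\prec_\M\Q_X$ for some $X\in\sX$.
\end{prop}

\begin{proof}
We repeatedly use transitivity to replace $\P$ by a copy of one of its corners.

Suppose first that $\widehat G=\La$. A countable group is exact if and only if its von Neumann algebra is weakly exact. Moreover, weak exactness of tracial algebras passes to subalgebras and amplifications \cite{Oz07}, \cite[Chapter 14]{BO08}. Since $\Delta(\Ga)$ is exact and $K\times T$ is not, $\P\not\prec_\M\L(\Delta(\Ga))$. By Theorem \ref{thm.known}(2), we may thus assume that $\P$ lies in a corner of $\L(\Ga\times T)$.

In both cases, $\P$ now lies in a corner of the algebra of a graph product, namely $\Ga$ or $\Ga\times T$. The conditional expectations onto the algebras of an exhausting sequence of finite subgraphs converge pointwise to the identity. By Theorem \ref{thm.known}(1) and Popa's criterion, $\P$ intertwines into one of these algebras. By Theorem \ref{thm.known}(3), we may then assume that $\P$ lies in a corner of the algebra of a finite complete subgraph.

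No two of the vertices $K_X$ are adjacent. So the group of this subgraph has the form $K_0\times H$, where $K_0$ is contained in some $\widehat K_X$, and $H$ is a finite product of groups $C_v$ and $F_v$. The group $H$ has the Haagerup property. Apply Theorem \ref{thm.known}(1) to the multipliers of positive definite functions on $H$ which vanish at infinity and tend to $1$ pointwise. It follows that there is no sequence in $\sU(\P)$ all of whose $\L(K_0)$-valued Fourier coefficients tend to $0$ in $\|\cdot\|_2$. Hence $\P\prec\L(K_0)$.
\end{proof}

Let $(\sG',w')$ be a second weighted graph, whose associated objects carry primes. We use the same case of \eqref{eq.conv} for both graphs. For the rest of this section, assume that $\M$ and $\M'$ are stably isomorphic. Realize them as corners $p\widetilde\M p$ and $p'\widetilde\M p'$ of one II$_1$ factor. For $X\in\sX$ and $Y\in\sX'$, put
\[
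\V_{X,Y}=\I(\Q_X,\Q'_Y),\qquad\V'_{Y,X}=\I(\Q'_Y,\Q_X).
\]
The space $\V_{X,Y}$ is a $\P_X$-$\P'_Y$-bimodule. So its left support $z_{X,Y}$ belongs to $\cZ_X$, and its right support $z'_{X,Y}$ belongs to $\cZ'_Y$.

\begin{prop}\label{prop.morita}
We have $\V_{X,Y}^*=\V'_{Y,X}$, as well as $\sum_Yz_{X,Y}=p$ and $\sum_Xz'_{X,Y}=p'$. There is an isomorphism $\varphi_{X,Y}:\cZ_Xz_{X,Y}\to\cZ'_Yz'_{X,Y}$ such that $ax=x\varphi_{X,Y}(a)$ for all $a\in\cZ_Xz_{X,Y}$ and $x\in\V_{X,Y}$.
\end{prop}

\begin{proof}
If $r\in\cZ_X$ is a nonzero projection, then a corner of $\Q_Xr$ is unitarily conjugate into $\M'$. By Proposition \ref{prop.locate}, $r\V_{X,Y}\neq0$ for some $Y$. Thus $\bigvee_Yz_{X,Y}=p$. Symmetrically, for fixed $Y$ the left supports of the spaces $\V'_{Y,X}$ have supremum $p'$. By Lemma \ref{lem.int}(1) and \eqref{eq.mal},
\begin{equation}\label{eq.prod}
\V_{X,Y}\V'_{Y,X}\subset\P_X,\qquad\V_{X,Y}\V'_{Y,X_1}=0\quad(X_1\neq X),
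\end{equation}
and the symmetric statements hold too.

Fix $X$ and $Y$, and abbreviate $\V=\V_{X,Y}$, $\V'=\V'_{Y,X}$, $\P=\P_X$ and $\P'=\P'_Y$. What we have just shown implies:
\begin{equation}\label{eq.nondeg}
\text{if $x\in\V$ and $x\V'=0$, then $x=0$;}\qquad\text{if $y\in\V'$ and $y\V=0$, then $y=0$.}
\end{equation}

Let $z\in\cZ(\P)$ be the right support of $\V'$. For $x\in\V$ and $y\in\V'$ we have $xy\in\P$, so $(p-z)xy=xy(p-z)=0$. By \eqref{eq.nondeg}, $z\V=\V$.

Let $x_1,x_2\in\V$, $y\in\V'$ and $u\in\sU(\P)$. Then
\[
x_1^*(u^*y^*yu)x_2=(yux_1)^*(yux_2)\in\P'.
\]
Since $\P^c=\cZ(\P)$, averaging over $u$ gives $x_1^*hx_2\in\P'$, where $h=E_{\cZ(\P)}(y^*y)$. Replace $x_2$ by $(h+\varepsilon p)^{-1}x_2$ and let $\varepsilon\to0$. We get $\V^*s(h)\V\subset\P'$, where $s(h)$ is the support of $h$. The projections $c\in\cZ(\P)$ with $\V^*c\V\subset\P'$ are stable under taking subprojections and suprema. Also, $s(h)$ dominates the right support of $y$. Hence $\V^*\V=\V^*z\V\subset\P'$. Symmetrically, $\V'^*\V'\subset\P$.

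The $\sigma$-weakly closed span of $\V'\V$ is an ideal $\P'z_0$ of $\P'$, with $z_0$ a central projection. For $y\in\V'$ we have $(p'-z_0)y\V=0$, so $y=z_0y$ by \eqref{eq.nondeg}. Therefore $y^*=y^*z_0$ lies in the $\sigma$-weakly closed span of $y^*\V'\V$, and $y^*\V'\V\subset\P\V\subset\V$. So $\V'^*\subset\V$, and equality follows by symmetry.

Now \eqref{eq.prod} and its symmetric version show that the projections in each of the two sums are orthogonal. Finally, $\V$ is a Morita equivalence bimodule between $\P z_{X,Y}$ and $\P'z'_{X,Y}$, so it induces the required isomorphism of their centers.
\end{proof}

The next result shows that the isomorphisms $\varphi_{X,Y}$ are all restrictions of a single one.

\begin{thm}\label{thm.centers}
The map $\varphi=\varphi_{\emptyset,\emptyset}$ is an isomorphism from $\cZ_\emptyset$ onto $\cZ'_\emptyset$. For all $X\in\sX$ and $Y\in\sX'$,
\[
\varphi(z_{X,Y})=z'_{X,Y},\qquad\varphi(\cZ_Xz_{X,Y})=\cZ'_Yz'_{X,Y}.
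\]
\end{thm}

\begin{proof}
By Proposition \ref{prop.morita} and Lemma \ref{lem.int}(2),
\begin{equation}\label{eq.commutants}
\V_{X,Y}^*\subset\I(\N'_Y,\N_X),\qquad\V_{X,Y}\subset\I(\N_X,\N'_Y)\subset\I(\B,\N'_Y).
\end{equation}
If $Y\neq\emptyset$, then $\N'_Y$ unitally contains the nonamenable factor $\L(C'_v*F'_v)$ for $v\in Y$, while $\B$ is amenable. So $\V_{\emptyset,Y}=0$. Hence $z_{\emptyset,\emptyset}=p$, and symmetrically $z'_{\emptyset,\emptyset}=p'$. This proves the first assertion.

Let $x_0\in\V_{\emptyset,\emptyset}$ and $x\in\V_{X,Y}$. By \eqref{eq.commutants} and Lemma \ref{lem.int}(1), $x_0^*x\in\I(\B',\N'_Y)$. By Lemmas \ref{lem.int}(3) and \ref{lem.comm}(2), this element commutes with $e'_v$ for every $v\notin Y$, and therefore with $\cZ'_Y$. So for $b\in\cZ'_Y\subset\cZ'_\emptyset$,
\[
x_0^*\,\varphi^{-1}(b)\,x=b\,x_0^*x=x_0^*x\,b=x_0^*\,\varphi_{X,Y}^{-1}(bz'_{X,Y})\,x .
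\]
The left supports of $\V_{\emptyset,\emptyset}$ and $\V_{X,Y}$ are $p$ and $z_{X,Y}$. Hence
\[
\varphi^{-1}(b)\,z_{X,Y}=\varphi_{X,Y}^{-1}(bz'_{X,Y})\qquad(b\in\cZ'_Y).
\]
Taking $b=z'_{X,Y}$ gives $\varphi(z_{X,Y})\leq z'_{X,Y}$. The reverse inequality holds by symmetry. The last displayed formula now says that $\varphi$ extends $\varphi_{X,Y}$.
\end{proof}

\section{Classification of the factors}

\subsection{Recovering the weighted graph}

\begin{thm}\label{thm.rigid}
In either case of \eqref{eq.conv}, if $\L(\widehat G)$ and $\L(\widehat G')$ are stably isomorphic, then $(\sG,w)$ and $(\sG',w')$ are summably isomorphic.
\end{thm}

\begin{proof}
Identify $\cZ_\emptyset$ with $L^\infty(\Omega,\mu)$, where $\Omega=(\Z/2\Z)^\sV$ and $e_v$ is the indicator function of $\{\omega:\omega_v=1\}$. Then $\mu$ is the product measure with $\mu(\omega_v=1)=w(v)$. Let $\epsilon_v$ be the $v$-th basis vector. The countable group generated by the $\epsilon_v$ acts on $\Omega$ by translations. This action is free and nonsingular, and it is ergodic by Kolmogorov's zero-one law. The algebra $\cZ_X$ consists of the functions invariant under the finite group $\Omega_X=\langle\epsilon_v:v\in X\rangle$. We use the same notation, with primes, for the second graph.

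The isomorphism $\varphi$ of Theorem \ref{thm.centers} is induced by a nonsingular isomorphism $\Phi:\Omega\to\Omega'$. The projection $z_{X,Y}$ corresponds to an $\Omega_X$-invariant set. By Theorem \ref{thm.centers}, on this set the coordinates of $\Phi$ outside $Y$ are $\Omega_X$-invariant. The symmetric statement holds for $\Phi^{-1}$. Therefore
\begin{equation}\label{eq.cosets}
\Phi(\omega+\Omega_X)=\Phi(\omega)+\Omega'_Y\qquad\text{for almost every $\omega$ in the set $z_{X,Y}$.}
\end{equation}
In particular, $|X|=|Y|$ whenever $z_{X,Y}\neq0$.

Apply \eqref{eq.cosets} to singletons, and use the two partitions of unity in Proposition \ref{prop.morita}. For $\omega$ in an invariant conull set, we get a bijection $\sigma_\omega:\sV\to\sV'$, depending measurably on $\omega$, such that
\[
\Phi(\omega+\epsilon_v)=\Phi(\omega)+\epsilon_{\sigma_\omega(v)} .
\]
Clearly $\sigma_{\omega+\epsilon_v}(v)=\sigma_\omega(v)$. For $u\neq v$, computing $\Phi(\omega+\epsilon_u+\epsilon_v)-\Phi(\omega)$ in two ways gives
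\[
\epsilon_{\sigma_\omega(u)}+\epsilon_{\sigma_{\omega+\epsilon_u}(v)}=\epsilon_{\sigma_\omega(v)}+\epsilon_{\sigma_{\omega+\epsilon_v}(u)}\neq0 .
\]
As $\sigma_\omega(u)\neq\sigma_\omega(v)$, this forces $\sigma_{\omega+\epsilon_u}(v)=\sigma_\omega(v)$. By ergodicity, $\sigma_\omega$ is almost everywhere equal to a single bijection $\sigma$.

By \eqref{eq.cosets}, $z_{X,Y}\neq0$ implies $Y=\sigma(X)$. For every $X\in\sX$ there is $Y\in\sX'$ with $z_{X,Y}\neq0$, and conversely. So $\sigma(\sE)=\sE'$, that is, $\sigma$ is a graph isomorphism.

Each function $\omega\mapsto\Phi(\omega)_{\sigma(v)}-\omega_v$ is invariant, hence almost everywhere equal to a constant $c_v\in\Z/2\Z$. Thus $\Phi_*\mu$ is a product measure, and it is equivalent to $\mu'$. By Kakutani's theorem \cite{Ka48}, the squared Hellinger distances between their marginals are summable. All weights are at most $1/8$, so $c_v=1$ for only finitely many $v$, and
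\[
\sum_v\Big(\sqrt{w(v)}-\sqrt{w'(\sigma(v))}\Big)^2<\infty .
\]
If $a$ and $b$ are powers of $2$, then $|a-b|\leq6(\sqrt a-\sqrt b)^2$. Hence $\sigma$ is a summable isomorphism.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{B}]
Corollary \ref{cor.flex} gives (1)$\Rightarrow$(2). Assume (2), and fix an isomorphism $\alpha:\L(\Ga)\to\L(\Ga')$. The groups $\Ga$ and $\Ga'$ are icc, perfect and generated by involutions. By Theorem \ref{thm.envelope}, $\alpha$ extends to a trace-preserving isomorphism $\L(\Delta(\Ga))\to\L(\Delta(\Ga'))$. Together with $\alpha\otimes\operatorname{id}$, this gives an isomorphism from
\[
\L(\La)=\L(\Delta(\Ga))*_{\L(\Ga)}\big(\L(\Ga)\oo\L(T)\big)
\]
onto $\L(\La')$. So (2)$\Rightarrow$(4). The implications (2)$\Rightarrow$(3) and (4)$\Rightarrow$(5) are trivial. By Theorem \ref{thm.rigid}, each of (3) and (5) implies (1).
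\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Consider weighted graphs with vertex set $\mathbb N$, and let $m$ be as in Section \ref{sec.fg}. We check that the marked group $\La(\sG,w)$ can be chosen to depend in a Borel way on $(\sG,w)$. Elements of $\Ga(\sG,w)$ are represented by words in a countable alphabet, and whether a word is trivial depends on finitely many edges and weights. Enumerate the involutions according to their least representatives. A word in $f$ and $s$ is trivial, or belongs to $\Ga$, if and only if its $\Z$-component vanishes and its coordinates satisfy countably many Borel conditions. By the normal form theorem for amalgams, triviality of a word in the $m$ generators of $\La(\sG,w)$ is then a Borel condition.

Composing this assignment with the reduction of Theorem \ref{C}, and applying Theorem \ref{B}, gives the required map $x\mapsto\La_x$.

The upper bound is obtained as in \cite[Theorem 16]{ST09a}. To a countable group $\Ga$, associate the algebra $\L(\Ga)\otimes1$ acting on $\ell^2(\Ga)\otimes\ell^2(\mathbb N)\cong\ell^2(\mathbb N)$. This is a Borel map into the Effros Borel space of von Neumann algebras. Two such algebras are isomorphic if and only if they are unitarily conjugate. So W$^*$-equivalence, of $m$-generated or of countable groups, is Borel reducible to an orbit equivalence relation.
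\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
(1) Isomorphism of countable graphs is a non-Borel orbit equivalence relation, and turbulent orbit equivalence relations are not classifiable by countable structures (see \cite{Ga09}). Both reduce to W$^*$-equivalence by Theorem \ref{A}.

(2) Both relations are complete orbit equivalence relations, by \cite{EFPRTT13,Sa16} and \cite{Zi16} respectively.

(3) Orbits of Borel actions of Polish groups are Borel. So the upper bound in Theorem \ref{A} shows that every class is Borel. Taking preimages under a fixed Borel map raises Borel ranks by a bounded amount. If the ranks of the classes were bounded, the isomorphism classes of countable graphs would therefore have bounded ranks. By Sami's theorem (see \cite[Chapter 7]{BK96}), graph isomorphism would then be Borel, a contradiction.
\end{proof}

\end{document}
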